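\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\diag}{\textup{diag}}
\newcommand{\cu}{\textup{Cu}}
\newcommand{\her}{\textup{her}}
\newcommand{\sr}{\textup{sr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title{The stable rank and nonstable $K$-theory of a pure $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every pure $C^*$-algebra is $K$-stable, so in particular $K_1$-injective, and we compute its stable rank. The stable rank is infinite if there is a nonzero, unital, properly infinite quotient, and is at most two otherwise. It is one precisely when all quotients of the unitization are finite and all index maps vanish. We also show that $C_0(X,A)$ is pure whenever $A$ is. No simplicity, separability, exactness or finiteness is assumed. As an application, we determine the stable rank of $A\otimes W$ for every $C^*$-algebra $A$, where $W$ is the Razak--Jacelon algebra.
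\end{abstract}

\maketitle

\section{Introduction} \label{introduction}

The $K$-theory of a $C^*$-algebra is defined using matrices of unbounded size, and it is an old problem to decide how much of it can be seen in the algebra itself. Two notions measure this. One is Rieffel's \emph{stable rank} \cite{Rieffel}: $\sr(A)$ is the least $n$ such that the left invertible columns are dense in $\widetilde A^n$, where $\widetilde A$ is the minimal unitization of $A$. The other is Thomsen's \emph{$K$-stability} \cite{Thomsen}, which asks that passing from $A$ to $M_n(A)$ should not change the homotopy groups of the unitary group. For a unital algebra, it implies that the map $U(A)/U_0(A)\rightarrow K_1(A)$ is bijective. Injectivity of this map, or `$K_1$-injectivity', is now known to fail both for simple algebras \cite{Toms} and for properly infinite ones \cite{PI}, the latter answering a question from \cite{BRR}. Some regularity assumption is therefore needed.

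The traditional assumption is tensorial absorption of the Jiang--Su algebra $\mathcal{Z}$. Jiang \cite{Jiang} proved that $\mathcal{Z}$-stable algebras are $K$-stable. R\o rdam \cite{RorZ} proved that the simple, unital, finite ones have stable rank one, and Fu, Li and Lin \cite{FLL} removed the need for a unit. Less is known about the stable rank in the presence of ideals. Robert \cite{Robert} showed that a $\mathcal{Z}$-stable algebra $A$ whose quotients are projectionless lies in the closure of the invertible elements of $\widetilde A$, and Santiago \cite{Santiago} showed that $\sr(A\otimes W)=1$ when $A$ is approximately subhomogeneous. Here $W$ is the simple, monotracial, stably projectionless algebra with trivial $K$-theory studied by Jacelon in \cite{Jacelon}.

Outside the nuclear world, $\mathcal{Z}$-stability is too much to ask, and its place is taken by Winter's notion of pureness \cite{Winter}. A $C^*$-algebra is \emph{pure} if its Cuntz semigroup is almost unperforated and almost divisible. This class contains all $\mathcal{Z}$-stable algebras and all purely infinite algebras, as well as $\mathrm{II}_1$ factors and the reduced $C^*$-algebras of nonabelian free groups \cite{AGKP}. A pure algebra need not have any nontrivial central sequences, so the arguments of Jiang and R\o rdam do not apply, and the problem is to determine its nonstable $K$-theory without them. In the simple case this was achieved by Lin \cite{Lin}.

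\begin{theorem}[Lin] \label{lin}
A finite, simple, pure $C^*$-algebra has stable rank one.
\end{theorem}

The goal of this article is to solve the problem for all pure $C^*$-algebras.

\begin{theorem} \label{kstable}
Every pure $C^*$-algebra is $K$-stable.
\end{theorem}

\begin{theorem} \label{rank}
Let $A$ be a pure $C^*$-algebra.
\begin{enumerate}[(i)]
\item If $A$ has a nonzero, unital, properly infinite quotient then $\sr(A)=\infty$. Otherwise $\sr(A)\le 2$.
\item $\sr(A)=1$ if and only if every quotient of $\widetilde A$ is finite and the index map $K_1(A/I)\rightarrow K_0(I)$ is zero for every ideal $I$ of $A$.
\end{enumerate}
\end{theorem}

Theorem \ref{rank} contains Theorem \ref{lin}, and as far as we know it is new even for separable, nuclear, $\mathcal{Z}$-stable algebras. It implies that $\sr(A\otimes W)\le 2$ for every $A$, the value being one exactly when no quotient of $A\otimes W$ has a nonzero projection (Corollary \ref{W}).

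To handle homotopies we need to know that pureness passes to algebras of continuous functions. Seth and Vilalta \cite{SV} took up this question and answered it for algebras that are simple or whose quotients are stably finite. The purely infinite case follows from the recent theorem that purely infinite algebras are strongly purely infinite \cite{OpenAI}. We settle the general case, without using either result.

\begin{theorem} \label{functions}
If $A$ is pure then so is $C_0(X,A)$ for every locally compact Hausdorff space $X$.
\end{theorem}

The mechanism behind Theorems \ref{kstable} and \ref{rank} resembles a feature of the construction of $W$ in \cite[\S3]{Jacelon}. The building blocks used there, which are due to Razak, consist of paths that join
\[
\diag(\overbrace{c,\ldots,c}^{a+1}) \qquad \text{to} \qquad \diag(\overbrace{c,\ldots,c}^{a},0).
\]
The connecting maps are made by permuting blocks so that the empty one is in the last place, and joining the permutations by a path of unitaries. We make a similar passage from $a+1$ blocks to $a$ blocks, but for the support of a unitary. The problems that we meet are easily solved by a unitary over $A$ that is allowed to occupy a large number of extra copies of a small hereditary subalgebra. We empty one block inside $A$ along a path of unitaries, permute it into the last place, and discard it. The empty block can be created afresh each time, so all of the extra copies can be removed. The use of an empty block to approximate by invertible elements goes back to R\o rdam \cite{RorUHF}.

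What has to be supplied is the path of unitaries. For this we show that any two sufficiently small equivalent blocks in a pure algebra can be moved onto each other (Proposition \ref{move}). The delicate case is when the two blocks leave no common room. We confine this behaviour to a single quotient, in which it forces the existence of properly infinite projections.

Section \ref{pure} collects notation and some consequences of pureness. In section \ref{motion} we move blocks, and in section \ref{continuous} we deduce Theorem \ref{functions} with the help of a theorem of Antoine, Perera, Thiel and Vilalta. Blocks are removed in section \ref{removal}. Theorems \ref{kstable} and \ref{rank} then follow in sections \ref{nonstable} and \ref{stable rank}.

\section{Pure $C^*$-algebras} \label{pure}

Throughout, ideals are closed and two-sided. For a positive element $a$ of a $C^*$-algebra $B$, we write $\her(a)=\overline{aBa}$, and $\langle a\rangle$ for the ideal generated by $a$. We denote by $U(B)$ the group of unitaries in $1+B$, and by $U_0(B)$ its identity component. These groups do not depend on the unital algebra in which $1+B$ is formed.

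\subsection*{Cuntz comparison.} We write $a\precsim b$ for Cuntz subequivalence and $[a]$ for the class of $a$ in the Cuntz semigroup $\cu(B)$. The following standard facts (see \cite{RorUHF2}, \cite{APT}) will be used freely.
\begin{enumerate}[(i)]
\item If $a\le b+\epsilon 1$ then $(a-\epsilon)_+\precsim b$. In particular, $a\le b$ implies $(a-\epsilon)_+\precsim(b-\epsilon)_+$.
\item If $a\precsim b$ and $\epsilon>0$, then $(a-\epsilon)_+=d^*(b-\delta)_+d$ for some $d$ and some $\delta>0$.
\item If $a\in\langle b\rangle$ and $\epsilon>0$, then $[(a-\epsilon)_+]\le N[b]$ for some $N$.
\item $[a+b]\le[a]+[b]$, with equality if $ab=0$, and $[(x^*x-\epsilon)_+]=[(xx^*-\epsilon)_+]$ for $\epsilon\ge0$.
\end{enumerate}

\subsection*{Pureness.} The algebra $B$ is \emph{$(m,n)$-pure} if the following two conditions hold.
\begin{enumerate}[(a)]
\item If $x,y_0,\ldots,y_m\in\cu(B)$ and $(k_j+1)x\le k_jy_j$ for some $k_0,\ldots,k_m\ge1$, then $x\le y_0+\cdots+y_m$.
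\item For $a\in(B\otimes\mathcal{K})_+$, $\epsilon>0$ and $k\ge1$, there is $y\in\cu(B)$ with $ky\le[a]$ and $[(a-\epsilon)_+]\le(k+1)(n+1)y$.
\end{enumerate}
It is \emph{pure} if it is $(0,0)$-pure, in which case (a) is called almost unperforation and (b) almost divisibility. Pureness passes to hereditary subalgebras, quotients, matrix algebras, stabilizations and inductive limits, and $\mathcal{Z}$-stable algebras are pure (see \cite{RorZ}, \cite{APT}). We will need the main theorem of \cite{APTV}.

\begin{theorem}[Antoine--Perera--Thiel--Vilalta] \label{reduction}
A $C^*$-algebra that is $(m,n)$-pure for some $m$ and $n$ is pure.
\end{theorem}

\subsection*{Frames.} An \emph{$n$-frame of modulus $z$} is a tuple $x_1,\ldots,x_n\in B$ with $x_i^*x_j=\delta_{ij}z$. It \emph{lies in} a hereditary subalgebra $D$ if $x_ix_i^*\in D$ for all $i$. By (ii), if $n[z]\le[a]$ and $\epsilon>0$ then there is an $n$-frame of modulus $(z-\epsilon)_+$ lying in $\her(a)$.

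\begin{lemma} \label{divide}
Let $B$ be pure, $a\in B_+$, $\epsilon>0$ and $n\ge1$. There are pairwise orthogonal $r_1,\ldots,r_n\in\her(a)_+$ such that $[(r_i-t)_+]$ is independent of $i$ for each $t\ge0$, and
\[
[(a-\epsilon)_+]\le(n+1)[(r_1-1)_+].
\]
\end{lemma}

\begin{proof}
Choose $z\in(B\otimes\mathcal{K})_+$ with $n[z]\le[a]$ and $[(a-\epsilon/2)_+]\le(n+1)[z]$, and then $\delta>0$ with $[(a-\epsilon)_+]\le(n+1)[(z-2\delta)_+]$. Take an $n$-frame $(x_i)$ in $B\otimes\mathcal{K}$ of modulus $(z-\delta)_+$ lying in $\her(a)$, and put $r_i=\delta^{-1}x_ix_i^*$.
\end{proof}

\begin{lemma} \label{small}
Let $D_1$ and $D_2$ be full hereditary subalgebras of a pure algebra $B$, and let $c\in B_+$, $\epsilon>0$ and $n\ge1$. There is $z\in B_+$ with $(c-\epsilon)_+\in\langle z\rangle$ such that an $n$-frame of modulus $z$ lies in each of $D_1$ and $D_2$.
\end{lemma}

\begin{proof}
There are $N$ and $d_j\in(D_j)_+$ with $[(c-\epsilon/2)_+]\le N[d_j]$ for $j=1,2$. Lemma \ref{divide} gives $r\in B_+$ with $n(N+1)[r]\le[(c-\epsilon/2)_+]$ and $(c-\epsilon)_+\in\langle(r-1)_+\rangle$. By almost unperforation $n[r]\le[d_j]$, so we can take $z=(r-1)_+$.
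\end{proof}

\subsection*{Projections.} The next lemma is the scaling element argument of Blackadar and Cuntz \cite{BC}.

\begin{lemma} \label{scaling}
If $c\in B_+$ and $2[c]\le[(c-\epsilon)_+]$ for some $\epsilon>0$, then $[c]=[p]$ for a projection $p\in B$.
\end{lemma}

\begin{proof}
Let $f:[0,\infty)\rightarrow[0,1]$ be continuous, zero on $[0,\epsilon/2]$ and one on $[\epsilon,\infty)$. There is a frame $s_1,s_2$ of modulus $f(c)$ lying in $\her((c-\epsilon)_+)$. Since $f(c)s_i=s_i$, the element $v=s_1+(1-f(c))^{1/2}$ is an isometry in $1+\her(c)$, and $v^*s_2=0$. So $p=1-vv^*\in\her(c)$ satisfies $ps_2=s_2$, whence $[c]\le[f(c)]\le[p]\le[c]$.
\end{proof}

\section{The motion of frames} \label{motion}

In this section we prove the following.

\begin{proposition} \label{move}
Let $B$ be pure and let $(x_i)$ and $(y_i)$ be $7k$-frames of the same modulus $z$, both lying in a hereditary subalgebra $D$. Then for every $\varphi\in C_c(0,\infty)$ there is $u\in U_0(D)$ such that
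\[
ux_i\varphi(z)=y_i\varphi(z) \qquad \text{for } 1\le i\le k.
\]
\end{proposition}

We need two lemmas. For $x,y\in B$, put $d(x,y)=\inf\{\|ux-y\| : u\in U_0(B)\}$. This is a pseudometric on $B$.

\begin{lemma} \label{rotation}
If $x^*x=y^*y$ then $d(x,y)\le2\|x^*y\|^{1/2}$.
\end{lemma}

\begin{proof}
Take $\gamma>\|x^*y\|$, and put $R=(x^*x+\gamma)^{-1}$ and $h=yRx^*-xRy^*$. Then $h$ is a skew-adjoint element of $B$, and
\[
y-hx=\gamma yR+xRy^*x, \qquad x+hy=\gamma xR+yRx^*y.
\]
Since $\|xR\|=\|yR\|\le1/(2\sqrt\gamma)$, both of these have norm at most $\sqrt\gamma$. The derivative of $t\mapsto e^{-th}(x\cos t+y\sin t)$ is $e^{-th}((y-hx)\cos t-(x+hy)\sin t)$. Integrating over $[0,\pi/2]$ gives $\|y-e^{\pi h/2}x\|\le2\sqrt\gamma$.
\end{proof}

\begin{lemma} \label{two projections}
Let $p$ and $q$ be equivalent projections in a pure algebra $B$ and let $\gamma>0$. There are positive elements $P\in pBp$ and $Q\in qBq$ of norm at most $2$ such that $\|PQ\|\le3\gamma$ and $p\in\langle(P-1/2)_+\rangle\cap\langle(Q-1/2)_+\rangle$.
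\end{lemma}

\begin{proof}
Let $f:[0,\infty)\rightarrow[0,1]$ be continuous, one on $[0,\gamma^2/2]$ and zero on $[\gamma^2,\infty)$. Put $P_0=f(pqp)$ and $Q_0=f(qpq)$, computed in $pBp$ and $qBq$ respectively. Then $\|P_0q\|\le\gamma$ and $\|pQ_0\|\le\gamma$.

By Lemma \ref{divide}, choose orthogonal $r_1,r_2\in\her((pqp-\gamma^2/4)_+)$ with
\begin{equation} \label{high}
(pqp-\gamma^2/2)_+\in\langle(r_1-1)_+\rangle=\langle(r_2-1)_+\rangle.
\end{equation}
Let $w=q\psi(pqp)r_2^{1/2}$, where $\psi(t)=1/\max(t,\gamma^2/4)$. Then $pw=r_2^{1/2}$, so $r_1w=r_1pw=0$ and $w^*w\ge r_2$. Set
\[
P=P_0+\min(r_1,1), \qquad Q=Q_0+\min(ww^*,1).
\]
The second summands are orthogonal, so $\|PQ\|\le2\|P_0q\|+\|pQ_0\|\le3\gamma$.

Let $\pi$ be an irreducible representation with $\pi(p)\ne0$, so that also $\pi(q)\ne0$. If $\|\pi(pq)\|^2\le\gamma^2/2$ then $\pi(P_0)=\pi(p)$ and $\pi(Q_0)=\pi(q)$. Otherwise $\|\pi(r_1)\|>1$ and $\|\pi(w)\|>1$ by (\ref{high}). In both cases $\pi(P)$ and $\pi(Q)$ have norm at least one, which proves the last assertion.
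\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
Suppose first that $k=1$ and $D=B$. Write $x=x_1$ and $y=y_1$. After rescaling, we may assume that $z$ and
\[
G=\sum_{i=2}^7(x_ix_i^*+y_iy_i^*)
\]
are contractions. Most of the work is to show that $d(x,y)=0$. We will find $x'$ and $y'$ such that consecutive terms of the list $x,x',y',y$ are nearly orthogonal, and apply Lemma \ref{rotation}.

Fix $\epsilon,\gamma>0$ and put
\[
z_j=(z-j\epsilon)_+, \qquad k_1=(xx^*-2\epsilon)_+, \qquad k_2=(yy^*-2\epsilon)_+,
\]
so that $[k_1]=[k_2]=[z_2]$. If $c\in B_+$ and $s\in B^{**}$ is the support projection of $(G-\gamma^{-2}c)_+$, then $scs\le\gamma^2sGs$, and so
\begin{equation} \label{support}
\|scs\|\le\gamma^2.
\end{equation}

\emph{Step 1: the common room.} Let $r=(G-\gamma^{-2}(k_1+k_2))_+$. As $6[z]\le[G]$, there is $\delta>0$ with $6[z_1]\le[(G-\delta)_+]$. Since $G\le(r-\delta)_++\gamma^{-2}(k_1+k_2)+\delta1$, we get $6[z_1]\le[(r-\delta)_+]+2[z_2]$. Lemma \ref{divide} now gives orthogonal $r_1,r_2\in\her(r)_+$, with $[(r_1-t)_+]=[(r_2-t)_+]$ for all $t\ge0$, such that
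\begin{equation} \label{count}
6[z_1]\le3[(r_1-1)_+]+2[z_2].
\end{equation}
Put $I=\langle(r_1-1)_+\rangle$, $e_j=\min(r_j,1)$ and
\[
a_1=(G-\gamma^{-2}(k_1+e_2))_+, \qquad a_2=(G-\gamma^{-2}(k_2+e_1))_+.
\]

We claim that $z\in\langle a_1\rangle$. Let $\pi$ be an irreducible representation with $\pi(z)\ne0$. It suffices to find a vector $\zeta$ at which the quadratic form of $\pi(G-\gamma^{-2}(k_1+e_2))$ is strictly positive. If $\pi(r_1)=0$ then $\pi(e_2)=0$, and any nonzero $\zeta$ in the range of $\pi(x_2)$ will do, because $k_1x_2=0$ and $G\ge x_2x_2^*$. If $\pi(r_1)\ne0$, take a nonzero $\zeta$ in the range of $\pi(r_1)$. It lies in the closed range of $\pi(r)$, so the form of $\pi(G-\gamma^{-2}(k_1+k_2))$ is strictly positive at $\zeta$. Since $k_2\ge0$ and $\pi(e_2)\zeta=0$, the claim follows. By symmetry, $z\in\langle a_2\rangle$.

\emph{Step 2: the quotient.} Denote images in the pure algebra $B/I$ by bars. By (\ref{count}) we have $6[\bar z_1]\le2[\bar z_2]$, so $2[\bar z_1]\le[\bar z_2]$ by almost unperforation. Lemma \ref{scaling} gives a projection $p\in B/I$, possibly zero, with $[p]=[\bar z_1]$ and hence $2[p]=[p]$. As $p\in\langle\bar a_j\rangle$, there is $N$ with $(N+1)[p]=[p]\le N[\bar a_j]$. Thus $p\precsim\bar a_j$, and $p$ is equivalent to a projection in $\her(\bar a_j)$.

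Apply Lemma \ref{two projections} to these two projections, and lift the resulting elements to positive $P_j\in\her(a_j)$ of norm at most $2$. Replacing $P_1$ by $P_1^{1/2}(1-e)P_1^{1/2}$, with $e$ far out in a quasicentral approximate unit of $I$, we can arrange that
\begin{equation} \label{lifts}
\|P_1P_2\|\le4\gamma \qquad \text{and} \qquad z_1\in I+\langle(P_j-1/2)_+\rangle \quad \text{for } j=1,2.
\end{equation}

\emph{Step 3: comparison.} Put $X_j=e_j+P_j$ and $b_j=(X_j-1/2)_+$, and let $q_j$ be the support projection of $b_j$. By (\ref{support}), we have $\|e_jk_j^{1/2}\|\le\gamma$, while $P_jk_j^{1/2}$, $P_1e_2$ and $e_1P_2$ have norm at most $2\gamma$. Hence $\|X_jk_j^{1/2}\|\le3\gamma$ and $\|X_1X_2\|\le8\gamma$. Since $q_j\le4X_j^2$, it follows that
\begin{equation} \label{angles}
\|q_jk_j^{1/2}\|\le6\gamma \qquad \text{and} \qquad \|q_1q_2\|\le32\gamma.
\end{equation}

Both $(r_1-1)_+$ and $(P_j-1/2)_+$ are Cuntz below $b_j$. So $z_1\in\langle b_j\rangle$ by (\ref{lifts}), and $[z_2]\le M[b_j]$ for some $M\ge1$. Moreover, (\ref{count}) gives $6[z_2]\le3[b_j]+2[z_2]$. By induction on $m$,
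\[
(4m+2)[z_2]\le3m[b_j]+2[z_2]\le(3m+2M)[b_j].
\]
Taking $m=2M$ and using almost unperforation, we obtain $z_2\precsim b_j$.

There are therefore $x',y'\in B$ with $x'^*x'=y'^*y'=z_3$, $q_1x'=x'$ and $q_2y'=y'$. Let $x=vz^{1/2}$ and $y=wz^{1/2}$ be the polar decompositions, and put $x''=vz_3^{1/2}$ and $y''=wz_3^{1/2}$. These are elements of $B$, independent of $\gamma$, with $x''x''^*\le k_1$ and $y''y''^*\le k_2$. By (\ref{angles}) and Lemma \ref{rotation},
\[
d(x'',y'')\le d(x'',x')+d(x',y')+d(y',y'')\le4\sqrt{6\gamma}+2\sqrt{32\gamma}.
\]
So $d(x'',y'')=0$. As $\|x-x''\|$ and $\|y-y''\|$ are at most $\sqrt{3\epsilon}$, we conclude that $d(x,y)=0$.

\emph{Step 4: exact equality.} Choose a positive $\chi\in C_c(0,\infty)$ such that $t\chi(t)^2\le1$, with equality on the support of $\varphi$. For $u_0\in U_0(B)$, consider the contractions $X=u_0x\chi(z)$ and $Y=y\chi(z)$ and the element
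\[
T=YX^*+(1-YY^*)^{1/2}(1-XX^*)^{1/2}\in1+B.
\]
We may choose $u_0$ so that $X$ is as close to $Y$ as we like, and hence so that $\|T-1\|<1$. The element $c=(\varphi/\chi)(z)$ satisfies $X^*Xc=Y^*Yc=c$, so $TXc=Yc$ and $T^*Yc=Xc$. Therefore $u_1=T|T|^{-1}\in U_0(B)$ satisfies $u_1Xc=Yc$. That is, $u_1u_0x\varphi(z)=y\varphi(z)$.

\emph{Step 5: the general case.} For $1\le l\le7$, put
\[
\hat x_l=\sum_{j=1}^kx_{(l-1)k+j}x_j^*, \qquad \hat y_l=\sum_{j=1}^ky_{(l-1)k+j}x_j^*.
\]
These are $7$-frames in the pure algebra $D$, with modulus $Z=\sum_{j\le k}x_jzx_j^*$. Choose $\psi\in C_c(0,\infty)$ with $t\psi(t^2)=\varphi(t)$, and $u\in U_0(D)$ with $u\hat x_1\psi(Z)=\hat y_1\psi(Z)$. For $i\le k$ we have $Zx_i=x_iz^2$, so multiplying on the right by $x_i$ gives $ux_i\varphi(z)=y_i\varphi(z)$.
\end{proof}

\section{Continuous functions} \label{continuous}

We now use Proposition \ref{move} to join frames that are defined over adjacent intervals.

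\begin{proof}[Proof of Theorem \ref{functions}]
The algebra $C_0(X,A)$ is an ideal in a quotient of an inductive limit of algebras of the form $C([0,1]^n,A)$. So it is enough to treat $C=C([0,1],A)$. We may assume that $A$, and hence $C$, is stable. We will show that $C$ is $(1,13)$-pure, which suffices by Theorem \ref{reduction}.

First, let $f,g_0,g_1\in C_+$. Then
\begin{equation} \label{colours}
f(t)\precsim g_j(t) \text{ for all $t$ and $j$} \quad \implies \quad [f]\le[g_0]+[g_1].
\end{equation}
Indeed, given $\epsilon>0$, let $(h_i)$ be the piecewise linear partition of unity associated with a sufficiently fine subdivision of $[0,1]$. There are $d_i\in A$ such that $\|d_i^*g_j(t)d_i-f(t)\|<\epsilon$ on the support of $h_i$, where $j\equiv i \bmod 2$. The elements $D_j=\sum_{i\equiv j}h_i^{1/2}d_i$ then satisfy $\|D_0^*g_0D_0+D_1^*g_1D_1-f\|\le\epsilon$. Together with almost unperforation of $\cu(A)$, (\ref{colours}) gives condition (a) with $m=1$.

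For (b), fix $f\in C_+$, $\epsilon>0$ and $k\ge1$. Call a pair $(t,\mathbf{x})$ \emph{large} if $t\in[0,1]$ and $\mathbf{x}$ is a $k$-frame lying in $\her(f(t))$ whose modulus $z$ satisfies
\[
[(f(t)-4\epsilon)_+]\le(7k+3)[(z-1)_+].
\]
We regard frames as rows. We claim that there is a continuous path $\tau\mapsto(t(\tau),\mathbf{x}(\tau))$ of large pairs such that $t:[0,1]\rightarrow[0,1]$ is nondecreasing and surjective.

Fix isometries $s_1,s_2\in M(A)$ with orthogonal ranges. Divide $[0,1]$ into finitely many closed intervals on which $f$ varies by less than $\epsilon$. If $J$ is one of them and $t_0\in J$, then the constant function $(f(t_0)-\epsilon)_+$ is Cuntz below $f|_J$ in $C(J,A)$. Lemma \ref{divide} gives $r\in A_+$ with
\[
7k[r]\le[(f(t_0)-\epsilon)_+] \qquad \text{and} \qquad [(f(t_0)-2\epsilon)_+]\le(7k+1)[(r-1)_+].
\]
So there is a $7k$-frame in $C(J,A)$, lying in $\her(f|_J)$, with constant modulus $z_J=2(r-1/2)_+$. We have
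\begin{equation} \label{size}
[(f(t)-3\epsilon)_+]\le(7k+1)[(z_J-1)_+] \qquad \text{for } t\in J.
\end{equation}
Over $J$, we use the first $k$ members of this frame, multiplied on the right by $s_1^*$.

Now let $t$ be the common endpoint of two intervals $J'$ and $J''$, and let $(x_i')$ and $(x_i'')$ be the values at $t$ of the two $7k$-frames. By Lemma \ref{divide}, there is a new $r\in A_+$ with
\[
(7k+2)[r]\le[(f(t)-3\epsilon)_+] \qquad \text{and} \qquad [(f(t)-4\epsilon)_+]\le(7k+3)[(r-1)_+].
\]
By (\ref{size}) and almost unperforation, $r\precsim z_{J'}$ and $r\precsim z_{J''}$. Hence there are $d',d''\in A$ such that the frames $(x_i'd')$ and $(x_i''d'')$ both have modulus $(r-1/4)_+$. Apply Proposition \ref{move}, and absorb a suitable function of this modulus into $d'$ and $d''$. We may then assume that the common modulus is $2(r-1/2)_+$, and that
\[
u\mathbf{x}'d'=\mathbf{x}''d'' \qquad \text{for some } u\in U_0(\her(f(t))),
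\]
where $\mathbf{x}'$ and $\mathbf{x}''$ consist of the first $k$ members. A path from $1$ to $u$ joins $(t,\mathbf{x}'d's_2^*)$ to $(t,\mathbf{x}''d''s_2^*)$ through large pairs.

It remains to join $\mathbf{x}'s_1^*$ to $\mathbf{x}'d's_2^*$, the case of $\mathbf{x}''$ being the same. We use the frames $\mathbf{x}'w$, where $w=\alpha s_1^*+\beta d's_2^*$ with $\alpha,\beta\in[0,1]$ and $\max(\alpha,\beta)=1$. The modulus of $\mathbf{x}'w$ is $w^*z_{J'}w$, and
\[
[(w^*z_{J'}w-1)_+]=\big[\big(\alpha^2z_{J'}+\beta^2z_{J'}^{1/2}d'd'^*z_{J'}^{1/2}-1\big)_+\big].
\]
This dominates $[(z_{J'}-1)_+]$ if $\alpha=1$, and $[(r-1)_+]$ if $\beta=1$. So all of these pairs are large, and the claim is proved.

Let $z(\tau)$ be the modulus of $\mathbf{x}(\tau)$ and let $g_n(\lambda)=\min(n\lambda,1)$. By Dini's theorem, there is $n$ such that
\[
\|\mathbf{x}(\tau)^*g_n(f(t(\tau)))\mathbf{x}(\tau)-1_k\otimes z(\tau)\|<1 \qquad \text{for all } \tau.
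\]
Replace $t$ by a homeomorphism of $[0,1]$ so close to it that this inequality persists and $f\circ t$ changes by less than $\epsilon$. After reparametrizing, $z$ becomes an element of $C_+$ with $k[(z-1)_+]\le[f]$ and
\[
[(f(t)-5\epsilon)_+]\le(7k+3)[(z(t)-1)_+] \qquad \text{for all } t.
\]
By (\ref{colours}), $[(f-5\epsilon)_+]\le14(k+1)[(z-1)_+]$. This is condition (b) with $n=13$.
\end{proof}

\section{The removal of a block} \label{removal}

Throughout this section, $B$ is a pure ideal in a unital $C^*$-algebra $E$. For $\xi\in E$, we write $\xi^\perp$ for the hereditary subalgebra $\{b\in B : b\xi=b^*\xi=0\}$. A frame $(x_i)$ lies in $\xi^\perp$ if and only if $x_i^*\xi=0$ for all $i$. Theorems \ref{kstable} and \ref{rank} will both be deduced from the following.

\begin{theorem} \label{extension}
Let $w\in1+B$ be a contraction, let $\xi\in E$ satisfy $w^*w\xi=\xi$, and put $\eta=w\xi$. If $\xi^\perp$ and $\eta^\perp$ are full in $B$, then there is $u\in U(B)$ such that $u\xi=\eta$ and $[u]=0$ in $K_1(B)$.
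\end{theorem}

We begin with the step that removes one block. Let $\xi,\eta\in E$, and suppose that $x_1,\ldots,x_7$ is a frame of modulus $z$ lying in both $\xi^\perp$ and $\eta^\perp$. Fix $\varphi\in C_c(0,\infty)$ such that $x=x_1\varphi(z)$ is a contraction, and put $g=x^*x$. Write $\delta_0,\ldots,\delta_n$ for the standard columns in $E^{n+1}$. We call $u\in U(M_{n+1}(B))$ a \emph{solution with $n$ blocks} if
\[
u\delta_0\xi=\delta_0\eta \qquad \text{and} \qquad u\delta_j(1-g)=\delta_j(1-g) \quad \text{for } 1\le j\le n.
\]

\begin{lemma} \label{drop}
If $n\ge1$ and $u$ is a solution with $n$ blocks, then there is a solution with $n-1$ blocks that has the same class in $K_1(B)$.
\end{lemma}

\begin{proof}
Let $D$ be the hereditary subalgebra consisting of those $b\in M_{n+1}(B)$ such that $b$ and $b^*$ annihilate the columns $\delta_0\eta$ and $\delta_j(1-g)$, $1\le j\le n$. The frames $(x_i\oplus0_n)$ and $(u(x_i\oplus0_n))$ have the same modulus. The first lies in $D$ because $x_i^*\eta=0$. The second does because $x_i^*\xi=0$ and $u$ is a solution. By Proposition \ref{move}, there is $v\in U_0(D)$ with $vu\delta_0x=\delta_0x$. So $vu$ is a solution with $n$ blocks which also fixes $\delta_0x$.

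Next we permute this empty block into the last place. Let $\sigma\in U(M_{n+1}(B))$ act on the coordinates $0$ and $n$ by
\[
\begin{pmatrix}(1-xx^*)^{1/2} & -x\\ x^* & (1-g)^{1/2}\end{pmatrix},
\]
and trivially on the others. Then $\sigma$ fixes $\delta_0\xi$, $\delta_0\eta$ and $\delta_1,\ldots,\delta_{n-1}$. The column $\sigma\delta_n=\delta_n(1-g)^{1/2}-\delta_0x$ is fixed by $vu$. Hence $\sigma^*vu\sigma$ fixes $\delta_n$, and it has the form $u'\oplus1$ with $u'$ a solution with $n-1$ blocks.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
For $t\in[0,1]$, put $w_t=(1-t)1+tw$ and consider the Halmos dilation
\[
V_t=\begin{pmatrix}w_t & -(1-w_tw_t^*)^{1/2}\\ (1-w_t^*w_t)^{1/2} & w_t^*\end{pmatrix}\in U(M_2(B)).
\]
Then $V_0=1$ and $V_1\delta_0\xi=\delta_0\eta$. Using an approximate unit, choose a contraction $c\in B_+$ and $\epsilon>0$ such that $e=(c-3\epsilon)_+$ satisfies
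\begin{equation} \label{unit}
\|\diag(0,1-e)(V_t-1)\|<\tfrac14 \quad \text{and} \quad \|\diag(0,1-e)(V_t^*-1)\|<\tfrac14 \quad \text{for all } t.
\end{equation}

By Lemma \ref{small}, there are $z\in B_+$ with $(c-\epsilon)_+\in\langle z\rangle$ and $49$-frames $(x_i)$ and $(y_i)$ of modulus $z$, lying in $\xi^\perp$ and $\eta^\perp$ respectively. For some $n$ we have $[(c-2\epsilon)_+]\le n[z]$. So there are $\gamma>0$ and $d_1,\ldots,d_n\in\overline{(z-\gamma)_+B}$ with $\sum_jd_j^*d_j=e$.

Choose $\psi\in C_c(0,\infty)$ with values in $[0,1]$ and equal to one on $[\gamma/2,\|z\|]$. Proposition \ref{move} gives $v\in U_0(B)$ with $vy_i\psi(z)=x_i\psi(z)$ for $i\le7$. The $7$-frame $(x_i\psi(z))_{i\le7}$ then lies in both $\xi^\perp$ and $(v\eta)^\perp$. Choose a positive $\varphi\in C_c(\gamma/2,\infty)$ with $\lambda\varphi(\lambda)^2\le1$, and with equality on $[\gamma,\|z\|]$. Note that $\varphi(z\psi(z)^2)=\varphi(z)$. We are thus in the setting of Lemma \ref{drop} for the pair $(\xi,v\eta)$, with $g=z\varphi(z)^2$, and we have $gd_j=d_j$ for every $j$.

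To produce a solution with $n$ blocks, let $S$ be the $(n+1)\times2$ matrix with columns $\delta_0$ and $\sum_{j=1}^n\delta_jd_j$, so that $S^*S=\diag(1,e)$. Put
\[
T_t=1+S(V_t-1)S^*\in1+M_{n+1}(B).
\]
Then
\[
1-T_t^*T_t=S(V_t^*-1)\diag(0,1-e)(V_t-1)S^*,
\]
and similarly for $1-T_tT_t^*$. By (\ref{unit}), each $T_t$ is invertible, so $V=T_1|T_1|^{-1}$ belongs to $U_0(M_{n+1}(B))$. We have $T_1\delta_0\xi=\delta_0\eta$ and $T_1^*\delta_0\eta=\delta_0\xi$. Also, $T_1$ and $T_1^*$ fix $\delta_j(1-g)$ for $j\ge1$, because $S^*\delta_j(1-g)=0$. These relations pass to $V$.

Hence $(v\oplus1_n)V$ is a solution with $n$ blocks for $(\xi,v\eta)$, and its $K_1$-class is zero. Applying Lemma \ref{drop} $n$ times, we obtain $u'\in U(B)$ with $u'\xi=v\eta$ and $[u']=0$. Take $u=v^*u'$.
\end{proof}

\section{$K$-stability} \label{nonstable}

\begin{proof}[Proof of Theorem \ref{kstable}]
Let $A$ be pure. We have $\pi_k(U(M_n(A)))=\pi_0(U(C_0(\mathbb{R}^k,M_n(A))))$, and $C_0(\mathbb{R}^k,M_n(A))$ is pure by Theorem \ref{functions}. It therefore suffices to prove that the natural map $U(B)/U_0(B)\rightarrow K_1(B)$ is bijective for every pure algebra $B$. Write $p=0\oplus1_n\in M_{n+1}(\widetilde B)$.

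For surjectivity, let $u\in U(M_{n+1}(B))$. In $M_{n+1}(B)$, the hereditary subalgebras $p^\perp=B\oplus0_n$ and $(up)^\perp=up^\perp u^*$ are full. Theorem \ref{extension}, with $w=u$ and $\xi=p$, gives $v\in U(M_{n+1}(B))$ with $[v]=0$ and $vp=up$. Then $v^*u=u'\oplus1_n$ for some $u'\in U(B)$, and $[u']=[u]$.

For injectivity, let $u\in U(B)$ with $[u]=0$. For some $n$, there is a path $(u_t)$ in $U(M_{n+1}(B))$ with $u_0=1$ and $u_1=u\oplus1_n$. We apply Theorem \ref{extension} to the ideal
\[
J=C_0((0,1),M_{n+1}(B)) \quad \text{of} \quad C([0,1],M_{n+1}(\widetilde B)),
\]
which is pure by Theorem \ref{functions}. Put
\[
\xi=p, \qquad \eta_t=u_tp, \qquad w=\eta+(1-\eta\eta^*)(1-p).
\]
Then $ww^*\le\eta\eta^*+(1-\eta\eta^*)=1$, $w\xi=\eta$ and $w^*\eta=\xi$. Since $w_t\in1+M_{n+1}(B)$ and $w_0=w_1=1$, we have $w\in1+J$. As before, $\xi^\perp$ and $\eta^\perp$ are full in $J$. So there is $v\in U(J)$ with $v_tp=u_tp$ for all $t$. Then $v_t^*u_t=u_t'\oplus1_n$, where $(u_t')$ is a path in $U(B)$ from $1$ to $u$.
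\end{proof}

In particular, the unitary in Theorem \ref{extension} lies in $U_0(B)$. There is a companion statement for projections.

\begin{corollary} \label{separative}
Let $A$ be pure and let $p,q,r\in A\otimes\mathcal{K}$ be projections with $r\in\langle p\rangle\cap\langle q\rangle$. If $p\oplus r$ and $q\oplus r$ are Murray--von Neumann equivalent, then so are $p$ and $q$.
\end{corollary}

\begin{proof}
Let $B=E$ be the corner with unit $p\oplus r$, and let $\xi=0\oplus r$. There is a partial isometry $w\in B$ such that $w^*w=\xi$ and $1-ww^*$ is equivalent to $q$. Both $1-\xi$ and $1-ww^*$ are full in $B$. By Theorem \ref{extension}, $w=u\xi$ for a unitary $u$, which conjugates $1-\xi$ to $1-ww^*$.
\end{proof}

\section{Stable rank} \label{stable rank}

\begin{proof}[Proof of Theorem \ref{rank}]
Suppose that $x$ is an element of $\widetilde A$, or a column over $\widetilde A$, and that $0<\epsilon<1$. We will use the notation
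\[
y=x\max(|x|,\epsilon)^{-1}, \qquad h=(|x|-\epsilon)_+, \qquad e=(\epsilon-|x|)_+, \qquad f=(\epsilon-|x^*|)_+.
\]
Then $y$ is a contraction, and
\begin{equation} \label{polar}
y^*yh=h, \qquad eh=0, \qquad fyh=yeh=0, \qquad \|x-yh\|\le\epsilon.
\end{equation}

(i) Stable rank does not increase in quotients, and it is infinite for a nonzero, unital, properly infinite algebra \cite[Theorem 4.3 and Proposition 6.5]{Rieffel}. This gives the first statement.

Suppose that $A$ has no such quotient, and let $x\in\widetilde A^2$ be a column. If $A$ is nonunital then, after a small perturbation and left multiplication by an invertible scalar matrix, we may assume that the scalar part of $x$ is $\delta_0$. Let $w$ be the $2\times2$ matrix with columns $y$ and $(1-yy^*)^{1/2}\delta_1$. This is a contraction in $1+M_2(A)$. Put $\xi=\diag(h,0)$ and $\eta=w\xi$, so that $\eta$ has columns $yh$ and $0$. By (\ref{polar}) we have $\xi^*(1-w^*w)\xi=0$, and so $w^*w\xi=\xi$.

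The hereditary subalgebra $\xi^\perp$ of $M_2(A)$ contains $0\oplus A$, so it is full. By (\ref{polar}), $\eta^\perp$ contains $fM_2(A)f$. If it were not full, there would be an irreducible representation $\pi$ of $A$ whose extension to $M_2(\widetilde A)$ annihilates $f$. The column $\pi(x)$ would then be right invertible, so $\pi(\widetilde A)$ would be properly infinite. A properly infinite algebra has no character, so this would force $\pi(A)=\pi(\widetilde A)$, contrary to our assumption.

Theorem \ref{extension} now gives a unitary $u\in M_2(\widetilde A)$ with $u\delta_0h=yh$. The column $u\delta_0(h+\epsilon)$ is left invertible and is within $2\epsilon$ of $x$. Thus $\sr(A)\le2$.

(ii) The necessity of the conditions is well known. Stable rank one implies finiteness and passes to quotients and matrix algebras \cite{Rieffel}. Hence every invertible matrix over $\widetilde A/I$ is a limit of images of invertible matrices over $\widetilde A$, and $K_1(A)\rightarrow K_1(A/I)$ is onto.

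Conversely, suppose that the conditions hold and let $x\in\widetilde A$. If $A$ is nonunital then we may assume that $x\in1+A$. In either case $e,f\in A$ and $y\in1+A$. In any quotient of $\widetilde A$, the element $e$ vanishes if and only if $y$ becomes an isometry, and $f$ vanishes if and only if $y^*$ does. Since these quotients are finite, $e$ and $f$ generate the same ideal $I$ of $A$, and the image $\bar y$ of $y$ belongs to $U(A/I)$.

The index map vanishes, so $[\bar y]$ comes from $K_1(A)$. By Theorem \ref{kstable} for $A$, there is $u_0\in U(A)$ with $[\bar u_0]=[\bar y]$. By the same theorem for $A/I$, the unitary $\bar u_0^*\bar y$ lies in $U_0(A/I)$, and so it lifts. Therefore $\bar y$ lifts to some $u\in U(A)$.

Now $w=u^*y$ is a contraction in $1+I$ with $w^*wh=h$. By (\ref{polar}), the hereditary subalgebras $h^\perp$ and $(wh)^\perp$ of $I$ contain the full elements $e$ and $u^*fu$ respectively. Theorem \ref{extension} gives $v\in U(I)$ with $vh=u^*yh$. The element $uv(h+\epsilon)$ is invertible and is within $2\epsilon$ of $x$.
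\end{proof}

Finally, we return to $W$, for which the $K$-theoretic condition disappears.

\begin{corollary} \label{W}
Let $A$ be any $C^*$-algebra. Then $\sr(A\otimes W)=1$ if no quotient of $A\otimes W$ contains a nonzero projection, and $\sr(A\otimes W)=2$ otherwise.
\end{corollary}

\begin{proof}
By \cite{Jacelon}, $W$ is simple, nuclear, nonunital and $\mathcal{Z}$-stable, satisfies the UCT and has trivial $K$-theory. So $B=A\otimes W$ is pure, and every ideal in a quotient of $B$ has the form $D\otimes W$ (see \cite[Corollary 9.4.6]{BO}). Such an algebra is nonunital unless it is zero, and it has trivial $K$-theory by the K\"unneth theorem \cite{Schochet}. In particular, $\sr(B)\le2$ by Theorem \ref{rank}(i), and all index maps vanish.

Since $B$ has no nonzero unital quotient, every proper ideal $I$ of $\widetilde B$ is contained in $B$. If $v\in\widetilde B/I$ is an isometry, then $1-vv^*$ is a projection in $B/I$. So if the quotients of $B$ are projectionless, Theorem \ref{rank}(ii) gives $\sr(B)=1$.

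Suppose instead that some quotient $B/I$ contains a nonzero projection $p$. The corner $p(B/I)p$ is Morita equivalent to $\langle p\rangle$, so its $K_0$-group is zero and it is not stably finite. As stable rank one passes to quotients and corners and implies stable finiteness, we have $\sr(B)\ne1$.
\end{proof}

\end{document}
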